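# The sharp bottom-spectrum inequality and its rigidity without spin or Novikov hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$ be a closed oriented manifold that is rationally essential, or that has spin universal cover and a nonzero higher $\widehat A$-genus. We prove that for every metric, the bottom of the spectrum of $-\frac{4n}{n-1}\Delta+R$ on the universal cover is nonpositive. It is zero exactly for Ricci-flat and hyperbolic metrics. There is no hypothesis on the fundamental group, and no spin hypothesis in the essential case. This contains the main theorems of Bei–Cecchini and of Wang–Zhu.

## 1. Introduction

Throughout, $(M^n,g)$ is closed and connected, $n\ge2$, $\Gamma=\pi_1(M)$, and $(X,g)$ is the universal cover. We write $R$ for scalar curvature, $\Delta=\operatorname{div}\nabla$, and $\lambda_0$ for the bottom of the spectrum of $-\Delta$ on $X$. *Hyperbolic* means of constant negative curvature. We study the inequality
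$$\min_M R\le-\frac{4n}{n-1}\lambda_0. \tag{1.1}$$

### Previous results

After work of Ono [On], Davaux [D] proved (1.1) for spin manifolds with certain index obstructions. The strongest results we know that include the equality case are the following.

* Wang–Zhu [WZ1, WZ2] prove (1.1), with rigidity, if $M$ is rationally essential, $X$ is spin, and $\Gamma$ satisfies the strong Novikov conjecture.
* Bei–Cecchini [BC, Theorem A] prove (1.1), with rigidity, if $M$ is spin and carries a closed two-form $\omega$ with exact lift and $\int_M\widehat A(TM)\,\omega^p\neq0$ for some $p\ge1$.

Both use the Dirac operator on $X$.

More recently, OpenAI [O1] proved that rationally essential manifolds admit no metric of positive scalar curvature. Ma–Wang–Xie–Yu–Zhu [MWXYZ] proved the same when $X$ is spin and some higher $\widehat A$-genus is nonzero. These theorems give $\min R\le0$. This is weaker than (1.1) whenever $\Gamma$ is nonamenable, since then $\lambda_0>0$ [Br]. For aspherical manifolds, the spectral width theorem [O2] gives (1.1) with the non-sharp constant $4$.

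### New results

Put
$$\Lambda(g)=\inf\Big\{\int_X\tfrac{4n}{n-1}|d\varphi|^2+R\varphi^2\ :\ \varphi\in C_c^\infty(X),\ \int_X\varphi^2=1\Big\}.$$
We regard classes in $H^*(\Gamma;\mathbb Q)$ as classes on $M$ through the classifying map.

**Theorem 1.** *Let $M$ be oriented, and assume one of the following.*

*(i) $M$ is rationally essential: $\int_M\alpha\ne0$ for some $\alpha\in H^n(\Gamma;\mathbb Q)$.*

*(ii) $X$ is spin, and $\int_M\widehat A(TM)\,\alpha\ne0$ for some $\alpha\in H^q(\Gamma;\mathbb Q)$ with $q\geq 0$.*

*Then $\Lambda(g)\le0$ for every metric $g$. Equality holds if and only if $g$ is Ricci-flat or hyperbolic. In case (i), a Ricci-flat metric is flat.*

Since $\Lambda(g)\ge\frac{4n}{n-1}\lambda_0+\min R$, we obtain:

**Corollary 2.** *Under (i) or (ii), inequality (1.1) holds. If equality holds and $\lambda_0>0$, then $g$ has constant curvature $-4\lambda_0/(n-1)^2$. If equality holds and $\lambda_0=0$, then $g$ is Ricci-flat, and it is flat in case (i).*

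The class of a closed two-form with exact lift comes from $H^2(\Gamma;\mathbb R)$. So Corollary 2 contains [BC, Theorem A], and Theorem 1 improves that result in three ways.

1. If $\int_M\omega^{n/2}\neq0$, no spin assumption is needed. In the remaining cases only $X$ has to be spin.
2. Powers of a degree-two class are replaced by arbitrary classes of $\Gamma$.
3. The pointwise bound on $R$ is replaced by a spectral one, including in the rigidity statement.

Case (i) also removes both the spin and the Novikov hypotheses from the theorem of Wang–Zhu. It applies to all closed oriented aspherical or symplectically aspherical manifolds, and to their connected sums with arbitrary closed oriented manifolds. We do not address [BC, Theorem B], whose hypothesis concerns the Dirac spectrum rather than topology.

### Method

The main new step is Theorem 6, which has no topological hypothesis. If $\Lambda(g)\ge0$ and $g$ is neither Ricci-flat nor hyperbolic, it assigns to each positive ground state on $X$ a metric of uniformly positive weighted scalar curvature. The sharp constant comes from one graph deformation along the ground state, in the spirit of Schoen and Yau's use of Jang's equation [SY1]. The borderline case uses a deformation of Bourguignon and Kazdan–Warner type. Compactness of ground states modulo deck transformations is used as in [BC].

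These metrics need not descend to $M$. However, ground states form a convex cone, so the metrics can be organized into a family over any parameter manifold.

We then follow the strategy of [O1], also used in [MWXYZ]. It consists of a parameter manifold, exponentially many distance coordinates, one graph deformation per coordinate, and a telescoping sum of inverse metrics. The main theorems of those papers start from positive scalar curvature on $M$ and do not apply here, so Sections 5–7 prove what we need in full.

Apart from classical elliptic theory and topology, the only external input is the band-width inequality.

**Band inequality.** *There is an absolute constant $C_*$ with the following property. Let $B$ be a compact connected oriented Riemannian manifold, of any dimension, with $R\ge\varepsilon>0$. Let $\Psi:B\to\mathbb T^{l-1}\times[0,1]$ be smooth and map boundary to boundary. Suppose that $\dim B=l$ and $\deg\Psi\neq0$, or that $B$ is spin and $\Psi$ has nonzero $\widehat A$-degree. Then the parts of $\partial B$ over $0$ and over $1$ are at distance at most $C_*/\sqrt\varepsilon$.*

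Here the $\widehat A$-degree is the $\widehat A$-genus of a regular fibre. The first case goes back to Gromov [G] and Schoen–Yau [SY2]. In all dimensions it is the case of [BZ, Theorem B] with a torus base, one interval, constant weight and $\lambda=-1$. The second case is [Z, Theorem 3.1 and Proposition 5.5].

## 2. Families and a graph equation

For a metric $\mathfrak g$ and a one-form $Y$, not necessarily closed, put
$$S(\mathfrak g,Y)=R_{\mathfrak g}-2\operatorname{div}Y-|Y|^2,\qquad \operatorname{div}_YV=\operatorname{div}V+Y(V).$$
Integration by parts and $4\varphi\langle Y,d\varphi\rangle\le|Y|^2\varphi^2+4|d\varphi|^2$ give, for compactly supported $\varphi$,
$$\int S(\mathfrak g,Y)\varphi^2\le\int4|d\varphi|^2+R_{\mathfrak g}\varphi^2. \tag{2.1}$$
In dimension $n$, if $\hat Y=Y-(n-1)d\phi$, the conformal change formulas give
$$e^{2\phi}S(e^{2\phi}\mathfrak g,\hat Y)=S(\mathfrak g,Y)+\tfrac1{n-1}\big(|Y|_{\mathfrak g}^2-|\hat Y|_{\mathfrak g}^2\big). \tag{2.2}$$

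Let $\Gamma$ act on a metrizable space $\mathcal P$.

* A *family* over $\mathcal P$ assigns to each $z\in\mathcal P$ a smooth tensor field $T_z$ on $X$, continuously in $C^\infty_{\rm loc}$, with $T_{\gamma z}=\gamma_*T_z$.
* A family is *bounded* if $\sup_{x,z}|\nabla^kT_z|_g<\infty$ for every $k\ge0$.
* A *pair* $(\mathfrak g,Y)$ consists of a bounded family of metrics with bounded inverses and a bounded family of one-forms.

All derivatives are taken along $X$.

We use Omori's maximum principle [Om]. On a complete manifold of bounded curvature, a smooth function $v$ that is bounded above has a maximizing sequence along which $|dv|\to0$ and $\nabla^2v\le o(1)$.

**Lemma 3.** *Let $(\mathfrak g,Y)$ be a pair, and let $f$ be a family of functions with $df$ bounded. Let $\psi:(-r,r)\to\mathbb R$, with $0<r\le\infty$, be a smooth odd bijection with $\inf\psi'>0$. Then there is a family $u$ such that $u-f$ is bounded, $\sup|u-f|<r$, and*
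$$\operatorname{div}_YV=\psi(u-f),\qquad V=\frac{\nabla u}{\sqrt{1+|du|^2}}.$$

*Proof.* Fix $z$. For $\tau\in[0,1]$ consider $\operatorname{div}_YV=\psi(v)$ with $u=\tau f+v$. Here $v$ lies in the uniform Hölder space $C^{2,\alpha}(X)$ and $\sup|v|<r$. For $\tau=0$ a solution is $v=0$.

The linearization is uniformly elliptic, with zeroth-order coefficient at most $-\inf\psi'$. By exhaustion, the maximum principle and Schauder estimates, it is an isomorphism $C^{2,\alpha}\to C^{0,\alpha}$. So solvability is open in $\tau$. Each solution has bounded derivatives of all orders. We now prove bounds independent of $\tau$ and $z$.

Omori's principle for $\pm v$ gives $\sup|\psi(v)|\le n\sup|\nabla^2f|+\sup|Y|$. Hence $v$ takes values in a fixed compact subinterval of $(-r,r)$.

Put $J=\sqrt{1+|du|^2}$, $\Pi=I-V\otimes V>0$ and $h=\operatorname{div}_YV$. Then $\nabla V=J^{-1}\Pi\nabla^2u$. It follows that $\operatorname{tr}(\nabla V\circ\nabla V)\ge0$ and $\nabla_VV=\Pi\nabla\log J$. Commuting derivatives gives
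$$V(h)=\operatorname{div}_Y(\Pi\nabla\log J)-\operatorname{tr}(\nabla V\circ\nabla V)-\operatorname{Ric}(V,V)+(\nabla_VY)(V).$$
Along an Omori sequence for $\log J$ we therefore have $\limsup V(h)\le\sup(|\operatorname{Ric}|+|\nabla Y|)$. On the other hand,
$$V(h)=\psi'(v)\,V(u-\tau f)\ge\psi'(v)\,(J-1-|df|).$$
This bounds $\sup J$, so the equation is uniformly elliptic. Interior Hölder gradient estimates and Schauder estimates [GT, Chapters 13 and 6] now bound all derivatives of $v$. By Arzelà–Ascoli, solvability is closed in $\tau$.

The difference of two solutions satisfies a linear equation of the type above, so the solution is unique. Uniqueness gives equivariance. Together with the uniform bounds, it also gives continuity in $z$. ∎

## 3. Stretching across level sets

Let $(\mathfrak g,Y)$ be a pair, and let $u$ be a family of functions with $du$ bounded. For an integer $j\ge1$ put
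$$s=|du|,\quad V=\frac{\nabla u}{\sqrt{1+s^2}},\quad b=|V|,\quad h=\operatorname{div}_YV,\quad p=b^{2j},\quad c=\sqrt{1-p}.$$
Where $du\ne0$, let $\nu=\nabla u/s$. Define a smooth metric $\mathfrak g'\geq\mathfrak g$ by
$$(\mathfrak g')^{-1}=\mathfrak g^{-1}-b^{2j-2}V\otimes V=\mathfrak g^{-1}-p\,\nu\otimes\nu. \tag{3.1}$$
Then
$$|du|^2_{\mathfrak g'}=c^2s^2=b^2+b^4+\dots+b^{2j}\le j. \tag{3.2}$$

**Lemma 4.** *(a) If $j=1$ and $Y'=Y+d\log c$, then $(\mathfrak g',Y')$ is a pair, and*
$$S(\mathfrak g',Y')+\tfrac1{n-1}|Y'|^2_{\mathfrak g'}\ \ge\ S(\mathfrak g,Y)+\tfrac1n|Y|^2_{\mathfrak g}+2V(h).$$

*(b) If $j\ge3$, there is $Y'$ such that $(\mathfrak g',Y')$ is a pair, and*
$$S(\mathfrak g',Y')\ge S(\mathfrak g,Y)+\theta\Big(\frac{h^2}{4j}+2\nu(h)\Big)$$
*for a function $\theta$ with $0\le\theta\le b^{2j-1}$. The last term is read as zero where $du=0$.*

*Proof.* Put $t=c$ in case (a) and $t=1-\frac p{2j}$ in case (b), and let $e=1-ct$. In case (a), $e=p$. In case (b),
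$$e=p\Big(\frac1{1+c}+\frac c{2j}\Big)\in[0,p].$$
Define
$$Y'=Y+d\log c+c^{-2}\Big[\frac{p-e}{b^2}\,h+\frac{j-1}2\,b^{2j-4}\,V(b^2)\Big]V^\flat.$$
The bracket vanishes in case (a). In case (b) it is smooth and forms a bounded family. Since $c$ is bounded away from zero, $(\mathfrak g',Y')$ is a pair.

In the interior of $\{du=0\}$ the data are unchanged and both claims are clear. By continuity it suffices to work where $du\ne0$.

*A formula for $S$.* Let $\Sigma$ be a level set of $u$, with second fundamental form $A$ and mean curvature $H_0=\operatorname{div}\nu$. Write $\top$ for restriction to $T\Sigma$, and put
$$a=(d\log s)^\top,\qquad y=Y(\nu),\qquad H=H_0+y.$$
The foliation by level sets has lapse $1/s$. The Gauss equation and the variation formula for mean curvature give
$$R=R_\Sigma-|A|^2-H_0^2-2\nu(H_0)+2\operatorname{div}_\Sigma a-2|a|^2.$$
Also $\operatorname{div}Y=\operatorname{div}_\Sigma Y^\top-\langle Y^\top,a\rangle+\nu(y)+H_0y$. Hence
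$$S(\mathfrak g,Y)=S(\mathfrak g|_\Sigma,Y^\top-a)-|a|^2-|A|^2-H^2-2\nu(H). \tag{3.3}$$

*The new data.* The metric on $\Sigma$ is unchanged, $\nu'=c\nu$ and $A'=cA$. Both $a$ and $Y^\top$ change by $(d\log c)^\top$, so the first term of (3.3) is unchanged. Moreover $a'=(1-\mu)a$, where
$$\mu=\frac{jb^{2j}(1-b^2)}{1-b^{2j}}\in[0,1].$$
Thus $|a|^2-|a'|^2\ge|a-a'|^2=|Y^\top-Y'^\top|^2$.

Put $\xi=\nu(\log b)$ and $\eta=h/b$, so that $H=\eta-\xi$. Let a dot denote $b\,\frac d{db}$, so that $\dot p=2jp$ and $\dot c=-jp/c$. The definition of $Y'$ gives $(Y'-Y)(\nu)=(pH-e\eta)/c^2$. Therefore
$$cH'=H-e\eta,\qquad\text{that is,}\qquad H'=t\eta-\xi/c.$$
Differentiating, and using $\nu(\eta)=\nu(h)/b-\xi\eta$, we get
$$c\,\nu(H')=\nu(H)-(\dot e-e)\xi\eta-\tfrac eb\,\nu(h)-\dot c\,\xi H'.$$
Subtracting the two instances of (3.3) yields
$$S(\mathfrak g',Y')-S(\mathfrak g,Y)\ge p|A|^2+|Y^\top-Y'^\top|^2+\mathcal Q+\tfrac{2e}b\,\nu(h), \tag{3.4}$$
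where
$$\begin{aligned}\mathcal Q&=H^2-H'^2+2\dot c\,\xi H'+2(\dot e-e)\xi\eta\\&=(1-t^2)\eta^2+2\Big(t\big(c+\tfrac1c\big)-2-c\dot t\Big)\xi\eta+\frac{(2j-1)p}{c^2}\,\xi^2.\end{aligned}$$

*Case (a).* The mixed coefficient vanishes, so $\mathcal Q\ge h^2$. Also $\frac eb\nu(h)=V(h)$. By Cauchy–Schwarz,
$$\tfrac1n|Y^\top|^2\le|Y^\top-Y'^\top|^2+\tfrac1{n-1}|Y'^\top|^2.$$
For the normal parts, we have $y'=Y'(\nu')=cy+\nu(c)$ and $h=b(H_0+y)+\nu(b)$. Since $b^2+c^2=1$, these give
$$y=cy'+bh-b\,(bH_0).$$
Cauchy–Schwarz and $H_0^2\le(n-1)|A|^2$ now give
$$y^2\le(n-1+b^2)\Big(\frac{y'^2}{n-1}+h^2+\frac{b^2H_0^2}{n-1}\Big)\le n\Big(\frac{y'^2}{n-1}+h^2+p|A|^2\Big).$$
Inserting the tangential and normal estimates in (3.4) proves (a).

*Case (b).* Here $\dot t=-p$, and
$$t\big(c+\tfrac1c\big)-2-c\dot t=\frac pc\Big(\frac{1-c}{1+c}+c^2-\frac{1+c^2}{2j}\Big).$$
The last bracket lies in $[-1,1]$, because $c^2\le\frac{2c}{1+c}$. Minimizing over $\xi$ gives
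$$\mathcal Q\ge p\Big(\frac1j-\frac1{4j^2}-\frac1{2j-1}\Big)\eta^2\ge\frac{p\,\eta^2}{4j}\ge\frac eb\cdot\frac{h^2}{4j}.$$
So (b) follows from (3.4) with $\theta=e/b$. ∎

The passage from $\frac1n$ to $\frac1{n-1}$ in part (a) takes the place of the refined Kato inequality in the spinorial proofs.

## 4. Ground states and the sharp constant

This section uses no topological hypothesis. Let $\mathcal C$ be the set of positive solutions on $X$ of
$$-\tfrac{4n}{n-1}\Delta\varphi+R\varphi=\Lambda(g)\,\varphi,$$
with the $C^\infty_{\rm loc}$ topology. It is a $\Gamma$-invariant convex cone. It is nonempty by [FS, Theorem 1], or by taking a first eigenfunction if $X$ is compact.

Define families over $\mathcal C$ by $w=2\log\varphi$ and $\sigma=\frac n{n-1}w$. With the notation $S_*(\mathfrak g,Y)=S(\mathfrak g,Y)+\frac1n|Y|^2$, the equation becomes
$$S_*(g,d\sigma)=R-\tfrac n{n-1}\big(2\Delta w+|dw|^2\big)=\Lambda(g). \tag{4.1}$$

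Fix $x_0\in X$. By the Harnack inequality and Schauder estimates, $dw$ is a bounded family and $\{\varphi\in\mathcal C:\varphi(x_0)=1\}$ is compact. Since $M$ is compact, we obtain the following principle.

**(E)** Let $\mathcal C'\subset\mathcal C$ be nonempty, closed, and invariant under $\Gamma$ and scaling. Then every continuous function on $X\times\mathcal C'$ that is invariant under $\Gamma$ and under scaling of $\varphi$ attains its extrema.

Consider the bounded family
$$T=\operatorname{Ric}-\nabla^2w+\tfrac1{n-1}\Big(dw\otimes dw-(\Delta w+|dw|^2)\,g\Big).$$

**Lemma 5.** *If $\Lambda(g)=0$ and $T_\varphi\equiv0$ for some $\varphi\in\mathcal C$, then $g$ is Ricci-flat or hyperbolic.*

*Proof.* By (E), among the $\varphi$ with $T_\varphi\equiv0$ we can choose one for which $E=|dw|^2$ attains its maximum on $X$. By (4.1), $\operatorname{tr}T=\frac1{n-1}(\Delta w+E)$. So $T=0$ gives
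$$\Delta w=-E,\qquad \operatorname{Ric}=\nabla^2w-\tfrac1{n-1}dw\otimes dw.$$
Put $U=\nabla^2w+\frac1{n-1}(Eg-dw\otimes dw)$. Then
$$|U|^2=|\nabla^2w|^2-\tfrac1{n-1}E^2-\tfrac1{n-1}\langle dw,dE\rangle,$$
and Bochner's formula becomes
$$\Delta E+\tfrac{n-3}{n-1}\langle dw,dE\rangle=2|U|^2.$$
By the strong maximum principle, $E$ is constant and $U=0$. If $E=0$, then $\operatorname{Ric}=0$.

Otherwise write $E=(n-1)^2k^2$ with $k>0$, and put $\rho=-w/((n-1)k)$. Then $|d\rho|=1$ and $\nabla^2\rho=k(g-d\rho^2)$. The flow of $\nabla\rho$ identifies $X$ with $(\mathbb R\times\Sigma,\ d\rho^2+e^{2k\rho}g_\Sigma)$. Planes tangent to $\Sigma$ have curvature $e^{-2k\rho}K_\Sigma-k^2$. This stays bounded as $\rho\to-\infty$, so $g_\Sigma$ is flat. Hence $g$ has constant curvature $-k^2$. ∎

**Theorem 6.** *Suppose that $\Lambda(g)\ge0$ and that $g$ is neither Ricci-flat nor hyperbolic. Then there are $\varepsilon>0$ and a pair $(\hat{\mathfrak g},\hat Y)$ over $\mathcal C$ with $\hat{\mathfrak g}\ge g$ and $S(\hat{\mathfrak g},\hat Y)\ge\varepsilon$.*

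*Proof.* **Step 1.** We find a pair $(\mathfrak g,Y)$ over $\mathcal C$ with
$$\inf\Big(S_*(\mathfrak g,Y)-\tfrac1{n-1}|Y-d\sigma|_{\mathfrak g}^2\Big)>0. \tag{4.2}$$
If $\Lambda(g)>0$, take $(g,d\sigma)$. Now assume $\Lambda(g)=0$.

For a symmetric two-tensor $k$, the standard variation formulas give
$$\begin{aligned}\frac d{d\tau}\Big|_0S_*(g+\tau k,d\sigma)={}&-\langle k,\operatorname{Ric}\rangle+\operatorname{div}\Big(\operatorname{div}k-d\operatorname{tr}k+\tfrac{2n}{n-1}k(\nabla w,\cdot)\Big)\\&-\tfrac n{n-1}\langle dw,d\operatorname{tr}k\rangle+\tfrac n{n-1}k(\nabla w,\nabla w).\end{aligned}$$
Using $\langle\operatorname{div}k,dw\rangle=\operatorname{div}(k(\nabla w,\cdot))-\langle k,\nabla^2w\rangle$, this equals $-\langle k,T\rangle+\operatorname{div}_{dw}Z_k$, where
$$Z_k=\operatorname{div}k-d\operatorname{tr}k+\tfrac{n+1}{n-1}k(\nabla w,\cdot)-\tfrac1{n-1}(\operatorname{tr}k)\,dw.$$
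For a one-form $Z$ we also have
$$\frac d{d\tau}\Big|_0S_*(g,d\sigma+\tau Z)=-2\operatorname{div}_{dw}Z.$$

Let $v$ be the unique bounded solution of
$$v-\operatorname{div}_{dw}(dv)=|T|^2.$$
By the linear theory used in Lemma 3, $v$ is a bounded family. It is nonnegative and invariant under scaling of $\varphi$. By Lemma 5, no $T_\varphi$ vanishes identically, so $v>0$ by the strong maximum principle. By (E), $\inf v>0$.

For small $\tau>0$ put
$$\mathfrak g=g-\tau T,\qquad Y=d\sigma+\tfrac\tau2\,(Z_{-T}-dv).$$
The $\tau$-derivative of $S_*(\mathfrak g,Y)$ at $0$ is $|T|^2+\operatorname{div}_{dw}(dv)=v$. All the families involved are bounded. Hence, uniformly,
$$S_*(\mathfrak g,Y)=\tau v+O(\tau^2),\qquad|Y-d\sigma|^2=O(\tau^2).$$
This gives (4.2) for small $\tau$.

**Step 2.** Let $\kappa>0$. Apply Lemma 3 to $(\mathfrak g,Y)$, with $f=\sigma/\kappa$ and $\psi(x)=\kappa^2x$. We get $u$ such that $\kappa u-\sigma$ is bounded and $h=\kappa(\kappa u-\sigma)$. Since $V(u)\ge0$ and $|V|\le1$, we have $V(h)\ge-\kappa|d\sigma|$.

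Let $(\mathfrak g',Y')$ be given by Lemma 4(a), and put
$$\phi=\tfrac1{n-1}(\log c+\sigma-\kappa u),\qquad\hat{\mathfrak g}=e^{2\phi}\mathfrak g',\qquad\hat Y=Y'-(n-1)d\phi.$$
The family $\phi$ is bounded, so $(\hat{\mathfrak g},\hat Y)$ is a pair. We have $\hat Y=Y-d\sigma+\kappa\,du$, so (3.2) gives $|\hat Y|_{\mathfrak g'}\le|Y-d\sigma|_{\mathfrak g}+\kappa$. By (2.2) and Lemma 4(a),
$$e^{2\phi}S(\hat{\mathfrak g},\hat Y)\ge S_*(\mathfrak g,Y)-2\kappa|d\sigma|_{\mathfrak g}-\tfrac1{n-1}\big(|Y-d\sigma|_{\mathfrak g}+\kappa\big)^2.$$
By (4.2), the right side has positive infimum for small $\kappa$. Fix such a $\kappa$. Since $\phi$ is bounded, $\inf S(\hat{\mathfrak g},\hat Y)>0$. Multiplying $\hat{\mathfrak g}$ by a large constant preserves this and gives $\hat{\mathfrak g}\ge g$. ∎

## 5. Shortening many functions

The next proposition is a version, for pairs, of the shortening estimate of [O1]. The estimate there has $\log N$ where we have $(\log N)^{3/2}$. The weaker bound is enough for us, and it follows quickly from Lemma 4(b).

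**Proposition 7.** *Let $(\mathfrak g,Y)$ be a pair, and let $f_1,\dots,f_N$ be bounded families of functions with $|df_i|_{\mathfrak g}\le1$. Let $j\ge3$ be an integer with $2^{j-1}\ge N$. For all $r,\delta>0$ there are a pair $(\mathfrak g',Y')$ and bounded families $f_i'$ with*
$$|f_i'-f_i|\le r,\qquad|df_i'|_{\mathfrak g'}\le\delta,\qquad S(\mathfrak g',Y')\ge S(\mathfrak g,Y)-C_0\,n\,j^{3/2}r^{-2}.$$
*Here $C_0$ is an absolute constant.*

*Proof.* We first describe one pass. Suppose $|df_i|_{\mathfrak g}\le\ell$ for all $i$. We will halve this bound, move each function by at most $r$, and decrease $S$ by at most $16\pi^2nj^{3/2}\ell^2/r^2$.

Put $L=2\sqrt j/\ell$, $\beta=4\pi j\ell/r$ and $(\mathfrak g_0,Y_0)=(\mathfrak g,Y)$. For $i=1,\dots,N$ in turn, apply Lemma 3 to the pair $(\mathfrak g_{i-1},Y_{i-1})$ and the function $Lf_i$ to solve
$$h=\beta\tan\Big(\frac\pi{2r}\Big(\frac uL-f_i\Big)\Big).$$
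Set $f_i'=u/L$, and let $(\mathfrak g_i,Y_i)$ be given by Lemma 4(b). Then $|f_i'-f_i|<r$. The metrics increase, so (3.2) gives $|df_i'|_{\mathfrak g_N}\le\sqrt j/L=\ell/2$.

In step $i$ put $\omega_i=(df_i(\nu)-s/L)_+$, with $\omega_i=0$ where $du=0$. Then $\omega_i\le\ell$. By the choice of $\beta$,
$$\frac{h^2}{4j}+2\nu(h)\ge\frac{h^2}{4j}-\frac\pi r\Big(\beta+\frac{h^2}\beta\Big)\omega_i\ge-\frac{\pi\beta}r\,\omega_i.$$
So the total decrease of $S$ at a given point is at most $\frac{\pi\beta}r\sum_ib_i^{2j-1}\omega_i$. The nonzero terms of this sum are of two kinds.

* If $s_i\le1$, then $b_i^2\le\frac12$, and the term is at most $\ell/N$.
* If $s_i>1$ and $\omega_i>0$, then $b_i^{-1}\le\sqrt2$ and $L\,df_i(\nu_i)>1$. The term is then at most
$$\sqrt2\,p_iL\,df_i(\nu_i)^2\le2\sqrt{2j}\,\ell\;p_i\,\mathfrak g_0(\nu_i,\nu_i).$$

By (3.1), $\sum_ip_i\,\nu_i\otimes\nu_i=\mathfrak g_0^{-1}-\mathfrak g_N^{-1}$. Contracting with $\mathfrak g_0$ gives $\sum_ip_i\,\mathfrak g_0(\nu_i,\nu_i)\le n$. Hence $\sum_ib_i^{2j-1}\omega_i\le4n\sqrt j\,\ell$, which proves the claim about one pass.

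Now perform passes $k=0,1,2,\dots$ with $\ell_k=2^{-k}$ and $r_k=\frac r4(\frac34)^k$. Stop once the gradient bound is at most $\delta$. The proposition follows from $\sum r_k\le r$ and $\sum\ell_k^2/r_k^2\le29/r^2$. ∎

## 6. A parameter manifold

Assume (i) or (ii), and put $q=n$ in case (i). For large $D$, let $\mathcal R$ be the Rips complex with vertex set $\Gamma$ whose simplices are the finite sets in which $d(\gamma x_0,\gamma'x_0)\le4D$ for all $\gamma,\gamma'$. Put
$$m=\#\{\gamma:d(x_0,\gamma x_0)\le4D\}.$$
Then $\dim\mathcal R<m$, and $\log m=O(D)$ by volume comparison.

Let $\tilde Q\to Q$ be a principal $\Gamma$-cover of a manifold. Put
$$W=(X\times\tilde Q)/\Gamma,\qquad\mathcal Z=(\mathcal R\times\tilde Q)/\Gamma.$$
Call a continuous equivariant map $F:X\times\tilde Q\to\mathcal R$ *admissible* if every vertex $\gamma$ in the support of $F(x,z)$ satisfies $d(x,\gamma x_0)\le2D$. Such an $F$ induces a proper map
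$$\bar F:W\to\mathcal Z,\qquad[x,z]\mapsto[F(x,z),z].$$
By linear interpolation, any two of these maps are properly homotopic.

Fix a triangulation of $M$, and label the vertices of its lift equivariantly by elements of $\Gamma$. For large $D$ this defines a simplicial map $F_0:X\to\mathcal R$, which is admissible as a map independent of $z$.

We use two theorems of Serre about a finite complex $K$.

* For odd $l$, every class in $H^l(K;\mathbb Q)$ has a nonzero multiple that is pulled back from the generator of $H^l(S^l)$ [Se, Chapter V].
* Every torsion class in $H^3(K;\mathbb Z)$ is the Dixmier–Douady class of a bundle of complex projective spaces [Gr, Théorème 1.6].

**Lemma 8.** *There are an oriented manifold $Q$, a principal $\Gamma$-cover $\tilde Q$, and a map $G:\mathcal Z\to S^l$, with $l\ge3$, equal to a base point $*$ outside a compact set, such that the following hold.*

1. *$Q$ is covered by $2m+7$ open sets over each of which $\tilde Q$ is trivial.*
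2. *In case (i), $\dim W=l$ and $G\circ\bar F$ has nonzero degree for every admissible $F$.*
3. *In case (ii), $W$ is spin and $G\circ\bar F$ has nonzero $\widehat A$-degree for every admissible $F$.*

*Proof.* Choose $d\in\{2m+5,2m+6\}$ with $q+d$ odd. By a mapping telescope, the $(m+1)$-skeleton of a countable simplicial $K(\Gamma,1)$ is homotopy equivalent to a locally finite polyhedron of dimension at most $m+2$. Embed this polyhedron properly in $\mathbb R^d$, and let $P$ be an open regular neighbourhood. Then $\pi_1P=\Gamma$, and the universal cover $\tilde P$ is $m$-connected.

Triangulate $P$. In the barycentric subdivision, the open stars of the barycentres of simplices of one fixed dimension are disjoint and contractible. So $P$ is covered by $d+1\le2m+7$ open sets over which $\tilde P$ is trivial. This property passes to any manifold mapping to $P$.

Let $W_P$ and $\mathcal Z_P$ be the spaces defined above for $Q=P$. We use rational simplicial cochains of finite support. Integration gives an exact sequence of complexes
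$$0\to K^*\to C_c^*(\tilde P)\to\mathbb Q[-d]\to0.$$
By Poincaré duality, $H^i(K^*)=0$ for $i\ge d-m$.

The modules $C_c^a(\mathcal R)$ are projective over $\mathbb Q\Gamma$, because stabilizers are finite. They vanish for $a\ge m$. Filtering by $a$ shows that $C_c^*(\mathcal R)\otimes_\Gamma K^*$ has no cohomology in degrees $\ge d$. Hence
$$H_c^{q+d}(\mathcal Z_P;\mathbb Q)=H^{q+d}\big(C_c^*(\mathcal R)\otimes_\Gamma C_c^*(\tilde P)\big)\longrightarrow H^q\big(C_c^*(\mathcal R)\otimes_\Gamma\mathbb Q\big) \tag{6.1}$$
is onto. Summation over $\Gamma$ identifies $C_c^*(\mathcal R)\otimes_\Gamma\mathbb Q$ with the complex of invariant cochains on $\mathcal R$.

Represent $\alpha$ by an invariant alternating cocycle on $\Gamma^{q+1}$. Its restriction to $\mathcal R$ pulls back under $F_0$ to a representative of $\alpha$ on $M$. Let $\Theta$ be a preimage under (6.1) of the class of this restriction. With $X$ in place of $\mathcal R$, the map (6.1) is integration along the fibres of $W_P\to M$. By naturality,
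$$\text{the fibre integral of }\bar F_0^*\Theta\text{ is }\pm\alpha. \tag{6.2}$$

*Case (i).* Take $Q=P$, $l=n+d$ and $\Theta'=\Theta$. Then $\int_W\bar F_0^*\Theta'\neq0$ by (6.2).

*Case (ii).* Since $X$ is spin, $w_2(M)$ comes from a class $\varpi\in H^2(\Gamma;\mathbb Z/2)$. Replace $P$ by the interior of a compact smooth domain, large enough to contain the projection of the support of $\Theta$.

Let $P_1\to P$ be a $\mathbb{CP}^k$-bundle whose Dixmier–Douady class is the integral Bockstein of $\varpi$. This class pulls back to zero on $P_1$, so $\varpi$ has an integral lift there. So does $w_2(P_1)$, because $TP$ is trivial and the vertical tangent bundle is complex. Hence there is a complex line bundle over $P_1$ whose total space $Q$ has $w_2(Q)=\varpi$. Let $\tilde Q$ be the pullback of $\tilde P$.

We have $TW=TM\oplus TQ$. The covers $X$ and $\tilde Q$ pull back to the same $\Gamma$-cover of $W$. So $w_2(W)=2\varpi=0$, and $W$ is spin.

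Let $\zeta$ be the Thom class of the line bundle times $\frac1{k+1}$ of the vertical Euler class of $P_1$. It has even degree, and its integral along the fibres of $Q\to P$ is $1$. By (6.2),
$$\int_W\widehat A(TW)\,\bar F_0^*\big(\Theta\,\zeta\,\widehat A(TQ)^{-1}\big)=\pm\int_M\widehat A(TM)\,\alpha\ne0.$$
So some homogeneous component $\Theta'\in H_c^l(\mathcal Z;\mathbb Q)$ of $\Theta\,\zeta\,\widehat A(TQ)^{-1}$ satisfies $\int_W\widehat A(TW)\,\bar F_0^*\Theta'\ne0$.

In both cases $l$ is odd and $l\ge d$. The class $\Theta'$ comes from a finite complex, obtained by collapsing a cofinite subcomplex of $\mathcal Z$. Serre's first theorem gives $G$ such that $G^*[S^l]$ is a nonzero multiple of $\Theta'$. This proves the claims for $F_0$, and by proper homotopy for every admissible $F$. ∎

## 7. Proof of Theorem 1

If $g$ has constant curvature $-k^2$, then $\lambda_0=(n-1)^2k^2/4$, so $\Lambda(g)=0$. If $g$ is Ricci-flat, then $X$ has polynomial volume growth, so $\lambda_0=0$ and $\Lambda(g)=0$.

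In the Ricci-flat case, the Cheeger–Gromoll theorem shows that $X$ is the product of $\mathbb R^k$ and a compact manifold, and that $\Gamma$ is virtually $\mathbb Z^k$. Under (i) we have $H^n(\Gamma;\mathbb Q)\neq0$, so $k=n$ and $g$ is flat.

It remains to derive a contradiction when $\Lambda(g)\ge0$ and $g$ is neither Ricci-flat nor hyperbolic. Take $\varepsilon$ and the pair over $\mathcal C$ from Theorem 6. For large $D$, take $Q$ and $G$ from Lemma 8.

**Step 1: a pair over $\tilde Q$.** Let $U_a$, for $1\le a\le2m+7$, be the open sets in Lemma 8. The trivializations are locally constant equivariant maps $\theta_a:\tilde Q|_{U_a}\to\Gamma$. Choose continuous functions $\chi_a:Q\to[0,1]$, supported in $U_a$, with $\max_a\chi_a=1$ everywhere.

Fix $\varphi_0\in\mathcal C$. Because $\mathcal C$ is a convex cone,
$$z\longmapsto\sum_a\chi_a(z)\;\varphi_0\circ\theta_a(z)^{-1}$$
is a continuous equivariant map $\tilde Q\to\mathcal C$. Pulling back gives a pair $(\mathfrak g,Y)$ over $\tilde Q$ with $\mathfrak g\ge g$ and $S(\mathfrak g,Y)\ge\varepsilon$. The constant $\varepsilon$ does not depend on $D$.

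**Step 2: coordinates.** Choose a smooth function $\rho:X\to[0,D]$ with $|d\rho|_g\le1$, supported in $B(x_0,2D)$ and equal to $D$ on $\bar B(x_0,\operatorname{diam}M)$. Each vertex of $\mathcal R$ has $m-1$ neighbours. So we can partition $\Gamma$ into sets $\Gamma_1,\dots,\Gamma_m$, none of which contains two adjacent vertices. Put
$$f_{a,i}(x,z)=\chi_a(z)\sum_{\gamma\in\Gamma_i}\rho\big(\gamma^{-1}\theta_a(z)^{-1}x\big).$$
The summands have disjoint supports. We thus have $N=(2m+7)m$ bounded families, with $|df_{a,i}|_{\mathfrak g}\le1$ and $\max_{a,i}f_{a,i}=D$ everywhere.

On $\{f_{a,i}>0\}$ put $\gamma_{a,i}=\theta_a(z)\gamma$, where $\gamma$ indexes the nonzero summand. This label is locally constant and equivariant, and $d(x,\gamma_{a,i}x_0)\le2D$.

**Step 3: shortening.** Take $r=D/3$ and $j=3+\lceil\log_2N\rceil$, so that $j=O(D)$. The loss in Proposition 7 is then $O(D^{-1/2})$. Fix $D$ so large that it is at most $\varepsilon/2$.

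This fixes $N$, $Q$, $l$ and $G$. After a small perturbation, we may assume that $G$ is uniformly Lipschitz in the $\mathcal R$-variable, for the $\ell^1$-metric on barycentric coordinates.

For any $\delta>0$, Proposition 7 gives $(\mathfrak g',Y')$ and $f'_{a,i}$ with
$$S(\mathfrak g',Y')\ge\varepsilon/2,\qquad|f'_{a,i}-f_{a,i}|\le D/3,\qquad|df'_{a,i}|_{\mathfrak g'}\le\delta.$$
The weights $t_{a,i}=(f'_{a,i}-D/2)_+$ are supported in $\{f_{a,i}\ge D/6\}$, and their sum is at least $D/6$. Therefore
$$F=\frac{\sum t_{a,i}\,\gamma_{a,i}}{\sum t_{a,i}}$$
is an admissible map. It is $(12N\delta/D)$-Lipschitz in $x$ with respect to $\mathfrak g'$.

Hence $\Phi=G\circ\bar F:W\to S^l$ is $C_1\delta$-Lipschitz along the fibres of $W\to Q$, with $C_1$ independent of $\delta$. It equals $*$ outside a compact set. It has nonzero degree in case (i), and nonzero $\widehat A$-degree in case (ii).

**Step 4: the total space.** Choose a compact smooth domain $\Omega\subset W$ whose interior contains the closure of $\{\Phi\neq*\}$.

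Using a fine partition of unity on $Q$, approximate $(\mathfrak g',Y')$ on $\Omega$ in the fibrewise $C^2$-norm by data that are smooth in all variables. Smooth $\Phi$ by mollifying in product charts, keeping it equal to $*$ near $\partial\Omega$ and outside $\Omega$. We keep the same notation. For close enough approximations, the degree or $\widehat A$-degree is unchanged, and along the fibres $S\ge\varepsilon/3$ and $|d\Phi|\le2C_1\delta$.

Fix a metric $g_Q$ on $Q$. Using the local product structure of $W$, put $\mathbf g=\mathfrak g'+\lambda^2g_Q$, and extend $Y'$ by zero in the $Q$-directions. In coordinates on $Q$ rescaled by $\lambda$, all $Q$-derivatives of the data tend to zero uniformly on $\Omega$ as $\lambda\to\infty$. So for large $\lambda$,
$$S(\mathbf g,Y')\ge\varepsilon/4,\qquad|d\Phi|_{\mathbf g}\le3C_1\delta\qquad\text{on }\Omega,$$
where $|d\Phi|$ is the operator norm.

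Let $e^{v/2}$ be a positive first Dirichlet eigenfunction of $-4\Delta_{\mathbf g}+R_{\mathbf g}$ on each component of $\Omega$. Then $S(\mathbf g,dv)$ equals the eigenvalue. By (2.1), $S(\mathbf g,dv)\ge\varepsilon/4$ in the interior of $\Omega$.

**Step 5: a wide band.** Fix an embedding $\mathbb T^{l-1}\times[0,3]\subset S^l\setminus\{*\}$, independent of $\delta$. Let $d_0>0$ be the distance between $\mathbb T^{l-1}\times[0,1]$ and $\mathbb T^{l-1}\times[2,3]$.

By Sard's theorem, choose $t_0\in(0,1)$ and $t_1\in(2,3)$ such that $\Phi$ is transverse to the corresponding tori. Then $\Phi^{-1}(\mathbb T^{l-1}\times[t_0,t_1])$ is a compact manifold with boundary in the interior of $\Omega$. On some component $B$ of it, $\Phi$ has nonzero degree in case (i), and nonzero $\widehat A$-degree in case (ii). In case (ii), $B$ is spin. The two parts of $\partial B$ are at distance at least $d_0/(3C_1\delta)$.

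Give $B\times\mathbb T^k$ the metric $\mathbf g+e^{2v/k}g_{\rm flat}$. Its scalar curvature is $S(\mathbf g,dv)-\frac1k|dv|^2$, which is at least $\varepsilon/5$ for large $k$. The distance between the two parts of the boundary is unchanged. The band inequality, applied to $\Phi\times\mathrm{id}$, gives
$$\frac{d_0}{3C_1\delta}\le C_*\sqrt{5/\varepsilon}.$$
None of $d_0$, $C_1$, $C_*$ and $\varepsilon$ depends on $\delta$. Taking $\delta$ small gives a contradiction, which proves Theorem 1. ∎

## References

[BC] F. Bei and S. Cecchini, *Geometric rigidity via almost-harmonic twisted spinors*, arXiv:2606.19567.

[BZ] Y. Bi and J. Zhu, *Positive scalar curvature obstructions via singular dimension descent*, arXiv:2606.20528.

[Br] R. Brooks, *The fundamental group and the spectrum of the Laplacian*, Comment. Math. Helv. 56 (1981), 581–598.

[D] H. Davaux, *An optimal inequality between scalar curvature and spectrum of the Laplacian*, Math. Ann. 327 (2003), 271–292.

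[FS] D. Fischer-Colbrie and R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature*, Comm. Pure Appl. Math. 33 (1980), 199–211.

[GT] D. Gilbarg and N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[G] M. Gromov, *Metric inequalities with scalar curvature*, Geom. Funct. Anal. 28 (2018), 645–726.

[Gr] A. Grothendieck, *Le groupe de Brauer I*, Séminaire Bourbaki, exposé 290 (1965).

[MWXYZ] Q. Ma, J. Wang, Z. Xie, G. Yu and B. Zhu, *Positive scalar curvature and higher $\widehat A$-genera*, arXiv:2612.11678.

[Om] H. Omori, *Isometric immersions of Riemannian manifolds*, J. Math. Soc. Japan 19 (1967), 205–214.

[On] K. Ono, *The scalar curvature and the spectrum of the Laplacian of spin manifolds*, Math. Ann. 281 (1988), 163–168.

[O1] OpenAI, *Positive scalar curvature forces rational inessentiality*, preprint, September 2026, github.com/openai/math.

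[O2] OpenAI, *Spectral scalar curvature and uniform Urysohn width*, preprint, October 2026, github.com/openai/math.

[SY1] R. Schoen and S.-T. Yau, *Proof of the positive mass theorem II*, Comm. Math. Phys. 79 (1981), 231–260.

[SY2] R. Schoen and S.-T. Yau, *Positive scalar curvature and minimal hypersurface singularities*, Surveys in Differential Geometry 24, International Press, 2022.

[Se] J.-P. Serre, *Groupes d'homotopie et classes de groupes abéliens*, Ann. of Math. 58 (1953), 258–294.

[WZ1] J. Wang and B. Zhu, *Sharp bottom spectrum and scalar curvature rigidity*, arXiv:2408.08245.

[WZ2] J. Wang and B. Zhu, *Scalar curvature, sharp bottom spectrum and geometric rigidity*, arXiv:2606.11957.

[Z] R. Zeidler, *Band width estimates via the Dirac operator*, J. Differential Geom. 122 (2022), 155–183.
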